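\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title[Rigidity of minimal mass blowup for the Zakharov system]{Rigidity of blowup solutions to the two dimensional Zakharov system at the mass of the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove rigidity for blowup solutions to the two dimensional Zakharov system at the ground state mass. Such solutions can only blow up in infinite time. We show that if the gradient grows at least like a fixed power of time, then it is asymptotic to $Ce^{ct}$, and the solution consists of a ground state collapsing at a fixed point and a free acoustic wave. Every rate $c>0$ and every finite energy acoustic wave occur. No symmetry, decay, or spectral assumption is made.
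\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Zakharov system \cite{Za} on $\R^2$,
\begin{equation}\label{Z}
iu_t+\Delta u=nu,\qquad n_t+\dv v=0,\qquad v_t+\nabla(n+|u|^2)=0 .
\end{equation}
Here $u$ is complex valued, $n$ is real valued, and $v$ is a real vector field. The divergence free part of $v$ is constant in time and decouples. We therefore take $(n,v)$ in the space $\cH$ of $L^2$ pairs with $\operatorname{curl}v=0$. Free acoustic waves are given by the unitary group $e^{t\cA_0}$ on $\cH$, where $\cA_0(n,v)=(-\dv v,-\nabla n)$.

Write $\|\cdot\|$ for the $L^2$ norm, $\rho=|u|^2$, and $q=n+\rho$. The system conserves the mass $\|u\|^2$, the momentum $\mathbf P=\int\operatorname{Im}(\bar u\nabla u)+nv$, and the energy
\begin{equation}\label{H}
H=\int|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2=\mathcal E(u)+\tfrac12\|q\|^2+\tfrac12\|v\|^2,
\end{equation}
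where $\mathcal E(u)=\int|\nabla u|^2-\frac12|u|^4$. Let $Q$ be the positive radial solution to $\Delta Q+Q^3=Q$, and let $M=\|Q\|^2$. By the sharp Gagliardo--Nirenberg inequality \cite{We83}, $\mathcal E(Q)=0$ and
\begin{equation}\label{GN}
\mathcal E(u)\ge0\qquad\text{whenever}\qquad\|u\|^2\le M .
\end{equation}

\begin{theorem}\label{lwp}
For data in $H^1\times\cH$ with $\|u_0\|^2\le M$, \eqref{Z} has a global solution in $C(\R;H^1\times\cH)$ that conserves mass, momentum, and energy. On compact time intervals the solution depends continuously on the data, higher regularity persists, and weak limits of bounded sequences of solutions are solutions.
\end{theorem}
\begin{proof}
The local theory is in \cite{BC} and \cite{GTV}. It bounds the solution in the Bourgain spaces where uniqueness holds, and these bounds pass to weak limits. Global existence up to and including mass $M$ was proved by Glangetas and Merle \cite{GM2}.
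\end{proof}

The threshold $M$ is sharp, since \cite{GM1} constructed self-similar solutions that blow up in finite time with mass arbitrarily close to $M$. See \cite{Me96b} for a lower bound on the rate of finite time blowup, \cite{GLM} for the stability of self-similar blowup, and \cite{KM} for the periodic problem.

Setting $q=0$ in the first equation of \eqref{Z} gives the cubic Schr\"odinger equation. Its blowup solutions of mass $M$ are known completely, by \cite{Me93} for finite time blowup in $H^1$ and by \cite{Do} in $L^2$. For \eqref{Z}, Theorem \ref{lwp} leaves open how a solution of mass $M$ may blow up in infinite time. We prove that, apart from a slow regime, there is only one way.

\begin{theorem}\label{main}
Let $(u,n,v)$ be a solution to \eqref{Z} with $\|u\|^2=M$ and $\|\nabla u(t)\|\to\infty$ as $t\to\infty$. Then exactly one of the following holds.
\begin{enumerate}
\item There exist $c>0$, $\lambda_0>0$, $x_0\in\R^2$, $Z_+\in\cH$, and a real function $\gamma(t)$ such that, with $\bar\lambda(t)=\lambda_0e^{-ct}$, for large $t$,
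\begin{equation}\label{profile}
\|e^{-i\gamma}\bar\lambda\,u(t,x_0+\bar\lambda\,\cdot)-Q\|_{H^1}+\|\bar\lambda^2n(t,x_0+\bar\lambda\,\cdot)+Q^2\|\lesssim e^{-ct/10},
\end{equation}
\begin{equation}\label{rad}
\|(n+|u|^2,v)(t)-e^{t\cA_0}Z_+\|_{H^{-4}}\lesssim e^{-ct}.
\end{equation}
\item The blowup is slow: $\log\|\nabla u(t)\|=o(t)$ and $\liminf_{t\to\infty}t^{-21}\|\nabla u(t)\|=0$.
\end{enumerate}
\end{theorem}

In particular, if $\|\nabla u(t)\|\gtrsim t^{21}$, then $e^{-ct}\|\nabla u(t)\|$ converges exponentially fast to a positive limit for some $c>0$. Rates such as $t^{100}$, $e^{\sqrt t}$, and $te^t$ are impossible. The list of asymptotic states in $(1)$ cannot be shortened.

\begin{theorem}\label{converse}
For any $c>0$, $\lambda_0>0$, $x_0\in\R^2$, and $Z_+\in\cH$, there is a solution of mass $M$ that satisfies \eqref{profile} and \eqref{rad}.
\end{theorem}

\begin{remark}
The exponent $21$ comes from the proof and is not expected to be optimal. We do not decide whether case $(2)$ occurs, or whether $(c,\lambda_0,x_0,Z_+)$ determines the solution up to a phase. Unbounded solutions for which $\|\nabla u(t)\|$ does not tend to infinity are not treated.
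\end{remark}

The exponential law is easy to predict. If $n\approx-\lambda^{-2}Q^2(x/\lambda)$, then the continuity equation forces $\|v\|^2\approx\kappa^2(\lambda_t/\lambda)^2$, where $\kappa=\|yQ^2\|$. Thus $\log\lambda$ moves like a free particle. The difficulty is to show that there is no friction, through radiation of sound or through absorption of Schr\"odinger mass.

The proof compares two estimates. A localized form of the virial identity of \cite{Me96a} shows that $\lambda_t/\lambda$ is almost increasing. As in \cite{Do}, the cutoff is placed far outside the soliton, so that the sign comes from \eqref{GN} and not from a spectral property. In the other direction, the energy in the core of the soliton is almost conserved, which bounds $|\lambda_t/\lambda|$ from above. This step uses an adiabatic estimate for $u$, related to those of \cite{FG} and \cite{LRSS} for the Landau--Pekar equations. It also uses local energy decay for the linearized acoustic equation. That equation may have embedded eigenvalues, which we carry along as additional modes of the core.

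Throughout the paper, $\ip{f,g}=\int fg$ is bilinear, $\|f\|_{H^{s,\nu}}=\|\ip y^\nu f\|_{H^s}$, and $\Lambda=1+y\cdot\nabla$.

\section{Spectral theory near $Q$}
Let $N_*=-Q^2$ and $\psi_*=Q/\sqrt M$.

\begin{lemma}\label{gs}
For real $N$ in a small $L^2$ ball about $N_*$, the lowest eigenvalue $e(N)$ of $-\Delta+N$ is simple, with positive normalized eigenfunction $\psi(N)$. The operator $L(N)=-\Delta+N-e(N)$ satisfies $\ip{Lf,\bar f}\gtrsim\|f\|_{H^1}^2$ for $f\perp\psi(N)$. Let $G(N)$ be the inverse of $L(N)$ on $\psi(N)^\perp$, extended by $G\psi=0$. Then $e$, $\psi$, and $G$ are smooth with bounded derivatives, with values in $\R$, $H^{2,10}$, and the bounded operators from $H^s$ to $H^{s+2}$, $-2\le s\le0$. Moreover,
\[
De[f]=\ip{f,\psi^2},\qquad D\psi[f]=-G(f\psi).
\]
\end{lemma}
\begin{proof}
Since $Q>0$, it is the ground state of $-\Delta+N_*$, with eigenvalue $-1$. Multiplication by $f\in L^2$ maps $H^{2,\nu}$ to $H^{0,\nu}$ with norm $O(\|f\|)$. Now apply analytic perturbation theory \cite{Ka}. The range of $s$ follows by duality and interpolation.
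\end{proof}

Write $L_*=L(N_*)$ and $G_*=G(N_*)$, and define
\[
\cV(N)=\tfrac12\|N\|^2+Me(N)=H(\sqrt M\psi(N),N,0)\ge0 .
\]
Then $\cV'(N)=N+M\psi(N)^2$, so $\cV(N_*)=0$, $\cV'(N_*)=0$, and
\[
\cV''(N_*)=1-K\ge0,\qquad Kf=2QG_*(Qf).
\]
The self-adjoint operator $K$ maps $H^{s,-\nu}$ to $H^{s+2,\nu}$ for all $s,\nu$. Let $\cV'''$ denote the third derivative at $N_*$. By Lemma \ref{gs},
\begin{equation}\label{third}
|\cV'''(f_1,f_2,f_3)|\lesssim\|f_1\|\,\|f_2\|\,\|f_3\|_{H^{-2,-10}} .
\end{equation}
The definitions of $e$, $\psi$, $G$, and $\cV$ extend to translates and dilates of the ball, and
\begin{equation}\label{scale}
\cV(\mu^2N(\mu\,\cdot+y_0))=\mu^2\cV(N).
\end{equation}

If $f=Kf$, then $f=2Q\phi$ with $\phi=G_*(Qf)$, and $L_+\phi$ is a multiple of $Q$, where $L_+=-\Delta+1-3Q^2$. Recall that $L_+\Lambda Q=-2Q$ and that $\ker L_+$ is spanned by $\partial_1Q,\partial_2Q$ (\cite{We85}, \cite{Kw}). Together with \eqref{scale}, this shows that $\ker(1-K)$ is spanned by
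\[
E_0=\dv(yQ^2),\qquad E_1=\partial_1Q^2,\qquad E_2=\partial_2Q^2 .
\]
Given Schwartz functions $Y_i$ with $\ip{E_i,Y_j}=\delta_{ij}$, let $Pf=f-\sum\ip{f,Y_i}E_i$. Since $K$ is compact, $1-K$ is coercive on the range of $P$. The linearized acoustic operator is
\[
\cA(r,w)=(-P\dv w,\,-\nabla(1-K)r),\qquad\cK=\cA-\cA_0 .
\]
The operator $\cK$ maps $H^{s,-\nu}$ to $H^{s+1,\nu}$ for all $s,\nu$, and its values have mean zero.

We use the translation representation of Lax and Phillips \cite{LP}. For $Z=(r,w)$, define $\cT Z(s,\theta)$ on $\R\times S^1$ by its Fourier transform in $s$,
\[
\widehat{\cT Z}(k,\theta)=C|k|^{1/2}\big(\hat r(k\theta)+\theta\cdot\hat w(k\theta)\big).
\]
For a suitable $C$, $\cT$ is unitary from the complexification of $\cH$ onto $L^2(\R\times S^1)$, and $\cT\cA_0=-\partial_s\cT$. Let $\|g\|_*=\|\ip s\cT g\|$. If $g\in H^{0,3}$, then $\hat g\in C^1\cap H^1$. Hence $\widehat{\cT g}$ has $3/4$ of a derivative in $k$ in $L^2$, and a full derivative if $\hat g(0)=0$. Using duality for the first inequality,
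\begin{equation}\label{T}
\|Z\|_{H^{0,-3}}\lesssim\|\ip s^{-3/4}\cT Z\|\quad(Z\in\cH),\qquad\|g\|_*\lesssim\|g\|_{H^{0,3}}\quad\Big(\int g=0\Big).
\end{equation}
Next, Hardy's inequality $\|F\|\le2\|s\partial_sF\|$, applied to $e^{i\omega s}\cT Z$, gives
\begin{equation}\label{hardy}
\|Z\|\le2\|(\cA_0-i\omega)Z\|_*,\qquad Z\in\cH,\quad\omega\in\R .
\end{equation}
Estimates of this kind go back to Agmon \cite{Ag}.

\begin{theorem}\label{modes}
The $L^2$ solutions to $-\Delta(1-K)A=\omega^2A$, for all $\omega>0$, span a finite dimensional space of Schwartz functions.
\end{theorem}
\begin{proof}
Since $(-\Delta-\omega^2)A=-\Delta KA$, we have $A\in H^\infty$, so $KA$ is Schwartz. Then $(|\xi|^2-\omega^2)\hat A$ is Schwartz. It vanishes on $|\xi|=\omega$ because $\hat A\in L^2$, and so $A$ is Schwartz.

For real solutions $A_k$, let $\Phi_k=(1-K)A_k$. Then $\omega_l^2\ip{\Phi_k,A_l}=\ip{\nabla\Phi_k,\nabla\Phi_l}$. Thus $\ip{(1-K)\cdot,\cdot}$ is positive definite on each eigenspace, and different eigenspaces are orthogonal for it. Normalize $\ip{\Phi_k,A_l}=\delta_{kl}$. The fields $W_k=\nabla\Phi_k/\omega_k$ are then orthonormal, and $\dv W_k=-\omega_kA_k$.

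Fix any $P$ as above. Then $Z_k=(PA_k,iW_k)$ satisfies $\cA Z_k=i\omega_kZ_k$ and $\|Z_k\|\ge1$. If there were infinitely many $Z_k$, they would converge weakly to zero, by orthogonality and coercivity. Since $\cK$ is compact from $\cH$ to the norm $\|\cdot\|_*$, \eqref{hardy} would give $1\le2\|\cK Z_k\|_*\to0$.
\end{proof}

Fix such a basis $A_1,\dots,A_J$, where possibly $J=0$, and keep the notation $\omega_k,\Phi_k,W_k$. Set
\[
Y_0=\kappa^{-2}\int_{|y|}^\infty sQ(s)^2\,ds,\qquad W_0=\kappa\nabla Y_0=-yQ^2/\kappa,\qquad\omega_0=0 .
\]
Since $\Phi_k\perp E_i$, the fields $W_0,\dots,W_J$ are orthonormal and orthogonal to $e_1Q^2$ and $e_2Q^2$. Also $\ip{E_i,Y_0}=\delta_{i0}$ and $\ip{A_k,Y_0}=0$. The functions $E_i,A_k$ are linearly independent, so we can choose Schwartz functions $Y_1,Y_2$ with $\ip{E_i,Y_j}=\delta_{ij}$ and $\ip{A_k,Y_j}=0$. This fixes $P$.

For $Z=(r,w)$, let $\Pi Z$ be the vector with entries
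\[
\ip{r,Y_i}\ \ (0\le i\le2),\quad\ip{r,\Phi_k}\ \ (1\le k\le J),\quad\ip{w,W_k}\ \ (0\le k\le J),\quad\ip{w,e_jQ^2}\ \ (j=1,2).
\]
Finally, let $|Z|_-=\|Z\|_{H^{-1,-3}}$.

\begin{theorem}[Local energy decay]\label{led}
Let $Z\in C(I;\cH)$ solve $Z_\tau=\cA Z+g_1+g_2$ on a compact interval $I$. Suppose $g_1$ has mean zero, and $g_1,g_2$ have curl free second components. Then, uniformly in $I$,
\[
\int_I|Z|_-^2\,d\tau\lesssim\sup_I\|Z\|^2+\int_I\big(\|g_1\|_{H^{-1,3}}^2+|\Pi Z|^2\big)d\tau+\Big(\int_I\|g_2\|_{H^{-1}}d\tau\Big)^2 .
\]
\end{theorem}
\begin{proof}
\textbf{Step 1: eigenfunctions.} Suppose $Z=(r,w)\in H^{-1}$ has $\operatorname{curl}w=0$, $\cA Z=i\omega Z$ with $\omega\in\R$, and $\Pi Z=0$. We claim $Z=0$. Since $\cA_0Z\in H^{-1}$, we have $Z\in L^2$.

If $\omega\ne0$, let $\Phi=(1-K)r$ and $A=-\omega^{-2}\Delta\Phi$. The equation gives $PA=r$, so $A\in L^2$ and $(1-K)A=\Phi$. Thus $A$ is a combination of the $A_k$, with coefficients $\ip{A,\Phi_k}=\ip{r,\Phi_k}=0$. Hence $Z=0$.

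If $\omega=0$, then $r\in\ker(1-K)$ and $r\perp Y_i$, so $r=0$. Also $\dv w=\dv((\beta_0y+\beta')Q^2)$ for some constants $\beta_0,\beta'$. Since $w$ is a gradient, $\|w\|^2=\ip{\bar w,(\beta_0y+\beta')Q^2}=0$.

\textbf{Step 2: a stationary estimate.} Conjugate by $\ip\nabla^{-1}$, writing $\tilde\cK=\ip\nabla^{-1}\cK\ip\nabla$ and $\tilde\Pi=\Pi\ip\nabla$. Then $\tilde\cK:H^{0,-3}\to H^{1,4}$. We claim that, uniformly in $\omega\in\R$,
\begin{equation}\label{stat}
\|Z\|\lesssim\|(i\omega-\cA_0-\tilde\cK)Z\|_*+|\tilde\Pi Z|,\qquad Z\in\cH .
\end{equation}
Otherwise there are $\omega_j$ and unit vectors $Z_j\rightharpoonup Z$ for which the right hand side tends to zero. By \eqref{hardy} and compactness, $1\le2\|\tilde\cK Z\|_*$, so $Z\ne0$. If $|\omega_j|\to\infty$, dividing the equation by $\omega_j$ gives $Z=0$. So a subsequence of $\omega_j$ converges, and $\ip\nabla Z$ contradicts Step 1.

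\textbf{Step 3.} Let $F=\cT\ip\nabla^{-1}Z$, and transport $\tilde\cK$, $\tilde\Pi$, and $g_i$ to $\R\times S^1$. A free wave $F_0(s-\tau)$ satisfies
\begin{equation}\label{free}
\int\|\ip s^{-3/4}F_0(s-\tau)\|^2d\tau\lesssim\|F_0\|^2 .
\end{equation}
By \eqref{T}, \eqref{free}, and Minkowski's inequality, we may subtract the free Duhamel integral of $g_2$ and assume $g_2=0$.

Extend $F$ by free waves, $F_-(s-\tau)$ before $I$ and $F_+(s-\tau)$ after $I$. Then $F_\tau+F_s=g:=1_I(\tilde\cK F+g_1)$, and $\ip sg\in L^2$. Let $\chi(s)$ be smooth, with $\chi=0$ for $s\le-1$ and $\chi=1$ for $s\ge1$. Set
\[
F^\sharp=\chi F_+(s-\tau)+(1-\chi)F_-(s-\tau),\qquad F^\flat=F-F^\sharp .
\]
For $s\ge1$, $F^\flat=-\int_s^\infty g(\tau+\sigma-s,\sigma)\,d\sigma$. A similar formula holds for $s\le-1$. Thus $F^\flat\in L^2_{\tau,s,\theta}$, by Hardy's inequality. It solves
\[
(\partial_\tau+\partial_s-\tilde\cK)F^\flat=1_Ig_1-1_{I^c}\tilde\cK F+\tilde\cK F^\sharp-\chi'(s)(F_+-F_-)(s-\tau).
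\]
By \eqref{T} and \eqref{free}, the last three terms, multiplied by $\ip s$, are $O(\sup_I\|Z\|)$ in $L^2_{\tau,s,\theta}$. The same bound holds for $\tilde\Pi F^\flat-1_I\Pi Z$ in $L^2_\tau$. Take the Fourier transform in $\tau$ and apply \eqref{stat} to bound $F^\flat$ in $L^2$. Since $|Z|_-\lesssim\|F^\flat\|+\|\ip s^{-3/4}F^\sharp\|$, the theorem follows.
\end{proof}

\section{Decomposition of the solution near $Q$}
From now on $\|u\|^2=M$ and $H+|\mathbf P|\le C_0$. Implicit constants in Sections 3--6 depend only on $C_0$. Call a time interval \emph{concentrated} if $\|\nabla u\|\ge C_1$ on it, where $C_1=C_1(C_0)$ is large. All estimates in Sections 3--6 are on concentrated intervals. By Theorem \ref{lwp}, it suffices to prove them for smooth solutions.

Given $\lambda>0$ and $x(t)\in\R^2$, let $Sf=\lambda^{-1}f((\cdot-x(t))/\lambda)$. This operator is unitary on $L^2$.

\begin{theorem}\label{decomp}
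On a concentrated interval there are $C^1$ functions $\lambda(t)\sim\|\nabla u(t)\|^{-1}$ and $x(t)$ such that
\begin{equation}\label{dec}
n=S(\lambda^{-1}N_*+R),\qquad v=SV,\qquad q=S\tilde q,\qquad u=\alpha S(\Psi+z),
\end{equation}
where $\Psi=\psi(N_*+\lambda R)$, $\alpha\in\mathbb C$, $\ip{R,Y_i}=0$, and $\ip{z,\Psi}=0$. Moreover,
\begin{equation}\label{apriori}
\|R\|+\|V\|+\|\tilde q\|\lesssim1,\qquad\|z\|_{H^1}\lesssim\lambda,\qquad|\ip{V,e_jQ^2}|\lesssim\lambda .
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{H} and \eqref{GN}, $\mathcal E(u)$, $\|q\|$, and $\|v\|$ are bounded. A sequence with mass $M$, $\|\nabla u_j\|=\|\nabla Q\|$, and $\mathcal E(u_j)\to0$ converges to $Q$ in $H^1$, up to translations and phases \cite{We86}. So a rescaled translate of $u$ is close to $e^{i\gamma}Q$, and the corresponding rescaling $N$ of $n=q-|u|^2$ is close to $N_*$ in $L^2$. Since $\ip{E_i,Y_j}=\delta_{ij}$, the implicit function theorem gives locally unique parameters for which $N=N_*+\lambda R$ with $R\perp Y_i$. They are $C^1$ in time because $n\in C^1_tH^{-1}$.

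Write $S^{-1}u=\alpha\Psi+u^\perp$ with $u^\perp\perp\Psi$. Then
\[
H=\lambda^{-2}\cV(N)+\lambda^{-2}\ip{L(N)u^\perp,\overline{u^\perp}}+\tfrac12\|V\|^2 .
\]
Coercivity gives $\|R\|\lesssim1$ and $\|u^\perp\|_{H^1}\lesssim\lambda$. Hence $|\alpha|^2=M+O(\lambda^2)$, and we set $z=u^\perp/\alpha$. Since $\Psi$ is real,
\begin{equation}\label{current}
\|\operatorname{Im}(\bar u\nabla u)\|_{L^1}\lesssim\lambda^{-1}\|z\|_{H^1}\lesssim1 .
\end{equation}
The last bound in \eqref{apriori} follows from $\int nv=-\lambda^{-1}\int Q^2V+\int RV$ and $|\mathbf P|\le C_0$.
\end{proof}

Write $z=z_1+iz_2$ and $m=\|z\|\lesssim\lambda$. Then $|\alpha|^2(1+m^2)=M$, and
\[
\lambda\tilde q=\cV'(N)+|\alpha|^2(2\Psi z_1+|z|^2-m^2\Psi^2).
\]
We have $\|\Psi-\psi_*\|_{H^2}\lesssim\lambda$ and $\|z\|_{L^4}^2\lesssim m\lambda$. Therefore, with errors in $L^2$,
\begin{equation}\label{q}
\begin{aligned}
\tilde q&=\lambda^{-1}\cV'(N)+f+O(m),\qquad f=2M\lambda^{-1}\psi_*z_1,\\
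\lambda^{-1}\cV'(N)&=(1-K)R+\tfrac\lambda2\cV'''(R,R,\cdot)+O(\lambda^2).
\end{aligned}
\end{equation}
Let $\beta_0=\lambda_t/\lambda$, $(\beta_1,\beta_2)=x_t/\lambda$, and $\cD=\beta_0\Lambda+\beta_1\partial_1+\beta_2\partial_2$. Then \eqref{Z} gives
\begin{equation}\label{RV}
R_t=\cD R-\lambda^{-1}\Big(\dv V+\sum\beta_iE_i\Big),\qquad V_t=\cD V-\lambda^{-1}\nabla\tilde q .
\end{equation}
Pairing the first equation with $Y_i$ gives $\beta_i=\ip{V,\nabla Y_i}+O(\lambda|\beta|)$. Thus $|\beta|\lesssim1$, and
\begin{equation}\label{beta}
\beta_i=\ip{V,\nabla Y_i}+O(\lambda),\qquad\frac{\lambda_t}\lambda=p+O(\lambda),\qquad\text{where}\quad p=-\kappa^{-2}\ip{V,yQ^2}.
\end{equation}
In particular, on a time interval of length one, $\lambda$ varies by a bounded factor and $x(t)$ varies by $O(\lambda)$.

Let $\delta_{x_0}$ be the Dirac mass at $x_0$. If $|x(t)-x_0|\lesssim\lambda$, then \eqref{dec} and \eqref{apriori} imply
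\begin{equation}\label{dirac}
|(\rho-M\delta_{x_0})^\wedge(\xi)|\lesssim\int\min(1,|\xi||x-x_0|)\,\rho\,dx\lesssim\lambda|\xi|+\lambda^2 .
\end{equation}
This will be used with the identity
\begin{equation}\label{diraceq}
(\partial_t-\cA_0)(n+M\delta_{x_0},v)=(0,-\nabla(\rho-M\delta_{x_0})).
\end{equation}

\section{A localized virial estimate}
For $t_1<t_2$, let $\cR(t_1,t_2)=\lambda(t_1)^{1/10}+\int_{t_1}^{t_2}\lambda^{1/10}dt$.

\begin{theorem}\label{virial}
There is $c_0>0$ such that, on any concentrated interval $[t_1,t_2]$,
\[
p(t_2)-p(t_1)\ge c_0\sum_{k=1}^J\int_{t_1}^{t_2}\ip{\tilde q,A_k}^2dt-C\cR(t_1,t_2).
\]
\end{theorem}
\begin{proof}
By summation, it suffices to take $t_2-t_1\le1$ and $x(t_1)=0$. Let $h=\lambda(t_1)$ and $\ell=h^{1/5}$. Let $\chi$ be a smooth, nonnegative, nonincreasing function of $|x|/\ell$, equal to $1$ for $|x|\le\ell$ and to $0$ for $|x|\ge2\ell$. Set
\[
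X=\frac x{|x|}\int_0^{|x|}\chi^2\,dr,\qquad\mathcal W(t)=\int X\cdot\big(\operatorname{Im}(\bar u\nabla u)+nv\big)dx .
\]
The matrix $\nabla X$ has eigenvalues $\chi^2$ and $\chi^2+\mu$. Here $\mu$ vanishes for $|x|\le\ell$, $0\le\mu\lesssim\ip{x/\ell}^{-1}$, and $|\nabla\mu|\lesssim\ell^{-1}$. Since $|X|\lesssim\ell$ and $X=x$ for $|x|\le\ell$, \eqref{apriori} and \eqref{current} give
\begin{equation}\label{W}
\mathcal W=-\ip{V,yQ^2}-\frac{x(t)}\lambda\cdot\int Q^2V+O(\ell)=\kappa^2p+O(\ell).
\end{equation}
Using $\operatorname{curl}v=0$ and $2n\rho+n^2=q^2-\rho^2$, a direct computation gives
\[
\mathcal W'=\int\partial_kX_j\big(2\operatorname{Re}\partial_j\bar u\,\partial_ku+v_jv_k\big)+\tfrac12\dv X\,(q^2-\rho^2-|v|^2)-\tfrac12\rho\,\Delta\dv X .
\]
By \eqref{apriori} and the decay of $\Psi$, $\int_{|x|>\ell}(\rho+\rho^2)\lesssim h^2$. Since $\int|\nabla(\chi u)|^2=\int\chi^2|\nabla u|^2-\rho\chi\Delta\chi$, it follows that
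\begin{equation}\label{W'}
\mathcal W'\ge2\mathcal E(\chi u)+\int\chi^2q^2+\tfrac12\int\mu(q^2-|v|^2)-Ch^2\ell^{-2}.
\end{equation}
The first term is nonnegative by \eqref{GN}. Also $\ip{\tilde q,A_k}^2\lesssim\int\chi^2q^2+h$, since $A_k$ is Schwartz. By \eqref{W} and \eqref{W'}, it remains to prove
\begin{equation}\label{lagr}
\Big|\int_{t_1}^{t_2}\!\!\int\mu(q^2-|v|^2)\,dx\,dt\Big|\lesssim h^{1/10}.
\end{equation}

Split $q$ and $v$ smoothly into low and high frequencies at $\Omega=h^{-3/10}$. Let $\phi=\Delta^{-1}\dv v_{hi}$. Then $\nabla\phi=v_{hi}$, $\phi_t=-q_{hi}$, and $\|\phi\|\lesssim\Omega^{-1}$. Therefore,
\[
\frac d{dt}\int\mu n\phi=-\int\mu(qq_{hi}-v\cdot v_{hi})+\int\phi\,v\cdot\nabla\mu+\int\mu\rho q_{hi}.
\]
Since $\|\mu\rho\|\lesssim h$ and $\|\mu n\|\lesssim1$, the time integral of $\int\mu(qq_{hi}-v\cdot v_{hi})$ is $O((\ell\Omega)^{-1}+h)=O(h^{1/10})$.

For the low frequencies, \eqref{dirac} bounds the low frequency parts of $\rho-M\delta_0$ and of its gradient by $h\Omega^3=h^{1/10}$ in $L^2$. So by \eqref{diraceq}, on $[t_1,t_2]$ the pair $(q_{lo},v_{lo})$ is within $O(h^{1/10})$ in $L^2$ of a free wave $e^{t\cA_0}Z$ with $\|Z\|\lesssim1$. Plancherel's theorem in $t$ and the trace theorem on circles give the standard bound
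\[
\int_\R\|\ip{x/\ell}^{-1}e^{t\cA_0}Z\|^2dt\lesssim\ell\|Z\|^2 .
\]
Hence $\int_{t_1}^{t_2}\|\mu(q_{lo},v_{lo})\|\,dt\lesssim\ell^{1/2}+h^{1/10}\lesssim h^{1/10}$. This proves \eqref{lagr}.
\end{proof}

\section{Almost conservation of the excited mass}
The quantity $m^2$ measures the mass of $u$ that is not in the ground state of $-\Delta+n$. It is an adiabatic invariant.

\begin{theorem}\label{adiab}
On any concentrated interval $[t_1,t_2]$,
\[
|m(t_2)^2-m(t_1)^2|\lesssim\lambda(t_1)^3+\lambda(t_2)^3+\int_{t_1}^{t_2}\lambda^3dt .
\]
\end{theorem}
\begin{proof}
Fix $t_0$, let $h=\lambda(t_0)$, and write $t=t_0+h\tau$ with $0\le\tau\le1$. In this proof only, define $N,V,\tilde q,\Psi,z$ using the frozen operator $S(t_0)$ in place of $S(t)$. This does not change $\alpha$ or $m$. The parameters have relative variation $O(h)$, so $\|N-N_*\|+\|z\|_{H^1}\lesssim h$. The first line of \eqref{q} holds with $h$ in place of $\lambda$. The equations are
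\[
N_\tau=-h\dv V,\qquad V_\tau=-\nabla\tilde q,\qquad ih\,\partial_\tau[\alpha(\Psi+z)]=(-\Delta+N)[\alpha(\Psi+z)].
\]
By Lemma \ref{gs}, $\Psi_\tau=hG(\Psi\dv V)$, which is $O(h)$ in $H^1$. Let $\sigma=\ip{z,\Psi_\tau}=O(hm)$. Projecting the Schr\"odinger equation onto $\Psi$ and its complement gives
\begin{equation}\label{zeq}
\alpha_\tau=\Big(-\frac{ie}h+\sigma\Big)\alpha,\qquad z_\tau=-\frac ihLz-\Psi_\tau-\sigma(\Psi+z).
\end{equation}
In particular, $\partial_\tau\log(1+m^2)=-2\ip{z_1,\Psi_\tau}$.

Let $\Xi=G\Psi_\tau=hG^2(\Psi\dv V)$, and set
\[
\mathfrak m=\log(1+m^2)-2h\ip{z_2,\Xi}=m^2+O(h^3).
\]
By scaling, $\mathfrak m(t)$ does not depend on the choice of $t_0$. By \eqref{zeq}, $\mathfrak m_\tau=-2h\ip{z_2,\Xi_\tau}+O(h^4)$. We will show that $\mathfrak m$ varies by $O(h^4)$ for $0\le\tau\le1$. The theorem then follows by dividing $[t_1,t_2]$ into such intervals.

In two dimensions $H^1\cdot H^2\subset H^1$, so $H^{-1}\cdot H^1\subset H^{-2}$. Therefore the operator
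\[
G_\tau=-G(N_\tau-e_\tau)G-\ip{\Psi,\cdot}G\Psi_\tau-\ip{G\Psi_\tau,\cdot}\Psi
\]
is $O(h)$ from $H^{-1}$ to $L^2$, and $\Psi_\tau\dv V$ is $O(h)$ in $H^{-2}$. It follows that, in $L^2$,
\[
\Xi_\tau=-hG^2(\Psi\Delta\tilde q)+O(h^2)=-hG_*^2(\psi_*\Delta\tilde q)+O(h^2).
\]

Let $\zeta=\zeta_1+i\zeta_2=h^{-1}(z-\ip{z,\psi_*}\psi_*)$. Then $\|\zeta\|_{H^1}\lesssim1$ and $z=h\zeta+O(h^2)$. Since $\|(L-L_*)z\|_{H^{-1}}\lesssim h^2$, \eqref{zeq} gives
\begin{equation}\label{zeta}
\zeta_\tau=-\frac ihL_*\zeta+O_{H^{-1}}(1).
\end{equation}
Let $\Sigma$ be the compression of the symmetric operator $\psi_*\Delta\psi_*$ to $\psi_*^\perp$. Set $B=G_*^2\Sigma$ and $\Theta=G_*^2(\psi_*\Delta h^{-1}\cV'(N))$. Then \eqref{q} gives
\begin{equation}\label{mtau}
\mathfrak m_\tau=2h^3\ip{\zeta_2,\Theta}+4Mh^3\ip{\zeta_2,B\zeta_1}+O(h^4).
\end{equation}

Both terms oscillate. For the first, $h^{-1}\partial_\tau\cV'(N)=-\dv V+2Mh^{-1}\Psi\Psi_\tau$ is bounded in $H^{-1}$. So $\Theta$ and $\Theta_\tau$ are bounded in $L^2$, and by \eqref{zeta},
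\[
\ip{\zeta_2,\Theta}=h\,\partial_\tau\ip{\zeta_1,G_*\Theta}+O(h).
\]
For the second, define symmetric operators on $\psi_*^\perp$ by
\[
U=-\tfrac12(G_*\Sigma G_*^2+G_*^2\Sigma G_*),\qquad D=\tfrac12\int_0^\infty e^{-sL_*}(B+B^*)e^{-sL_*}ds .
\]
They are bounded on $H^1\cap\psi_*^\perp$, and they satisfy
\[
L_*U-UL_*=\tfrac12(B-B^*),\qquad L_*D+DL_*=\tfrac12(B+B^*).
\]
Hence $L_*(U+D)-(U-D)L_*=B$, and by \eqref{zeta},
\[
\ip{\zeta_2,B\zeta_1}=\tfrac h2\,\partial_\tau\big[\ip{(U+D)\zeta_1,\zeta_1}+\ip{(U-D)\zeta_2,\zeta_2}\big]+O(h).
\]
Thus the integral of \eqref{mtau} over any subinterval of $[0,1]$ is $O(h^4)$.
\end{proof}

\section{Almost conservation of the energy of the core}
Let $a_k=\ip{R,\Phi_k}$ and $b_k=\ip{V,W_k}$, so that $b_0=\kappa p$. Write
\[
R_0=\sum_{k=1}^Ja_kA_k,\qquad V_0=\sum_{k=0}^Jb_kW_k,\qquad Z=(r,w)=(R-R_0,V-V_0).
\]
By construction and \eqref{apriori}, $\|Z\|\lesssim1$ and $|\Pi Z|\lesssim\lambda$. Define the energy of the core by
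\[
E_c=\kappa^2p^2+\sum_{k=1}^J(a_k^2+b_k^2).
\]

\begin{theorem}\label{core}
Suppose $m\le\lambda^{6/5}$ on a concentrated interval $[t_1,t_2]$. Then
\begin{align}
|E_c(t_2)-E_c(t_1)|+\sum_{k=1}^J\Big|\int_{t_1}^{t_2}(a_k^2-b_k^2)\,dt\Big|&\lesssim\lambda(t_1)^{1/5}+\int_{t_1}^{t_2}\lambda^{1/5}dt,\label{Ec}\\
|x(t_2)-x(t_1)|&\lesssim\lambda(t_1)^{6/5}+\int_{t_1}^{t_2}\lambda^{6/5}dt.\label{center}
\end{align}
\end{theorem}
\begin{proof}
By summation, it suffices to take $t_2-t_1\le\eta$, where $\eta>0$ is a small constant. Let $h=\lambda(t_1)$ and $\varepsilon(t)=|Z(t)|_-+h^{1/5}$.

\textbf{Step 1: the radiation.} We claim that
\begin{equation}\label{eps}
\int_{t_1}^{t_2}\varepsilon\,dt\lesssim h^{1/5}.
\end{equation}
By \eqref{q}, \eqref{RV}, and \eqref{beta},
\[
\lambda(\partial_t-\cD)(R,V)=\cA(R,V)-(0,\nabla f)+O_{H^{-1}}(\lambda).
\]
Pairing with $\Phi_k$ and $W_k$ gives
\[
\lambda a_k'=\omega_kb_k+O(\lambda),\qquad\lambda b_k'=-\omega_ka_k+\ip{f,\dv W_k}+O(\lambda),
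\]
where $a_0=0$. Also $\cA(R_0,V_0)=\sum_{k\ge1}\omega_k(b_kA_k,-a_kW_k)$. Subtracting,
\[
\lambda(\partial_t-\cD)Z=\cA Z+g_1+g_2,\qquad g_1=-\Big(0,\ \nabla f+\sum_{k=0}^J\ip{f,\dv W_k}W_k\Big).
\]
Here $g_1$ has mean zero, $\|g_1\|_{H^{-1,3}}\lesssim m/\lambda\lesssim h^{1/5}$, and $\|g_2\|_{H^{-1}}\lesssim h$.

Let $\Gamma=S(t_1)^{-1}S(t)$, $\tilde Z=\Gamma Z$, and $\tau=(t-t_1)/h$. Then
\[
\tilde Z_\tau=\cA\tilde Z+\Big(\frac h\lambda\Gamma\cK\Gamma^{-1}-\cK\Big)\tilde Z+\frac h\lambda\Gamma(g_1+g_2).
\]
Since $|\beta|\lesssim1$, the operators $\Gamma^{\pm1}$ are bounded on $H^{s,\nu}$, and $\Gamma^{\pm1}-1$ is $O(\eta)$ from $H^{s+1,\nu+1}$ to $H^{s,\nu}$. So the second term on the right has mean zero and is $O(\eta|\tilde Z|_-)$ in $H^{-1,3}$. Similarly, $|\Pi\tilde Z|\lesssim h+\eta|\tilde Z|_-$. The $\tau$ interval has length at most $\eta/h$, so Theorem \ref{led} gives
\[
\int|\tilde Z|_-^2d\tau\lesssim1+h^{2/5-1}+\eta^2\int|\tilde Z|_-^2d\tau .
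\]
For small $\eta$ the last term is absorbed. Thus $\int|Z|_-^2dt\lesssim h^{2/5}$, which proves \eqref{eps}.

For $j=1,2$ and $0\le k\le J$, we have $\ip{W_k,\nabla Y_j}=0$. So \eqref{beta} gives $\beta_j=O(\varepsilon)$, and \eqref{center} follows.

\textbf{Step 2: the modes.} The term $\lambda^{-1}\ip{f,\dv W_k}$ in $b_k'$ is large, but it is almost a time derivative. In the moving frame, \eqref{zeq} gives $\partial_tz_2=\cD z_2-\lambda^{-2}Lz_1+O(m)$. Let $\Theta_k=2MG_*(\psi_*\dv W_k)$. Since $\|(L-L_*)\Theta_k\|\lesssim\lambda$ and $\ip{z_1,\psi_*}=O(\lambda m)$,
\[
\frac d{dt}\ip{z_2,\Theta_k}=-\lambda^{-1}\ip{f,\dv W_k}+O(m/\lambda).
\]
Set $\tilde b_k=b_k+\ip{z_2,\Theta_k}=b_k+O(m)$. Pair \eqref{RV} with $\Phi_k$ and $W_k$ again, now keeping the terms of order one. By \eqref{third} and \eqref{q},
\begin{equation}\label{ode}
\begin{aligned}
a_k'&=\lambda^{-1}\omega_k\tilde b_k+p\ip{\Lambda R_0,\Phi_k}+O(\varepsilon),&&1\le k\le J,\\
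\tilde b_k'&=-\lambda^{-1}\omega_ka_k+p\ip{\Lambda V_0,W_k}+\tfrac12\cV'''(R_0,R_0,\dv W_k)+O(\varepsilon),&&0\le k\le J.
\end{aligned}
\end{equation}
In particular, $(\lambda a_k\tilde b_k)'=\omega_k(b_k^2-a_k^2)+O(\lambda)$. This bounds the second term in \eqref{Ec}.

Now let
\[
\tilde E_c=\tfrac12\sum_{k\ge1}a_k^2+\tfrac12\sum_{k\ge0}\tilde b_k^2+\tfrac\lambda6\cV'''(R_0,R_0,R_0)=\tfrac12E_c+O(\lambda).
\]
We have $\ip{\Lambda V_0,V_0}=0$ and $\dv V_0=-pE_0-\sum_{k\ge1}\omega_kb_kA_k$. Therefore \eqref{ode} gives
\begin{equation}\label{Ec'}
\tilde E_c'=p\Big[\ip{\Lambda R_0,(1-K)R_0}-\tfrac12\cV'''(R_0,R_0,E_0)\Big]+O(\varepsilon).
\end{equation}
The bracket vanishes by scaling. Indeed, differentiating \eqref{scale} in $\mu$ gives
\[
\ip{\cV'(N),(1+\Lambda)N}=2\cV(N).
\]
Take $N=N_*+sR_0$, note that $(1+\Lambda)N_*=-E_0$, and compare the coefficients of $s^2$. Now \eqref{eps} and \eqref{Ec'} complete the proof of \eqref{Ec}.
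\end{proof}

\section{Monotonicity of $\lambda$}
Let $u$ be as in Theorem \ref{main}. Then some half line $[T_0,\infty)$ is concentrated, and $\lambda(t)\to0$. Constants may now depend on the solution.

\begin{theorem}\label{dich}
Either $p(t)\to0$ as $t\to\infty$, or $\lambda(t)\lesssim e^{-\epsilon t}$ for some $\epsilon>0$.
\end{theorem}
\begin{proof}
Suppose $|p(t_j)|\ge4\epsilon$ for some $\epsilon>0$ and $t_j\to\infty$. Take $T$ large. On any interval $[t,t']\subset[T,\infty)$ where $|p|\ge2\epsilon$, \eqref{beta} gives $|\lambda_t/\lambda|\ge\epsilon$. Therefore $\cR(t,t')\lesssim_\epsilon\sup_{[T,\infty)}\lambda^{1/10}$. For large $T$, Theorem \ref{virial} then gives $p(t')\ge p(t)-\epsilon$.

If $p(t_j)\ge4\epsilon$ for some $t_j\ge T$, a continuity argument gives $p\ge3\epsilon$ on $[t_j,\infty)$. This contradicts $\lambda\to0$. So $p(t_j)\le-4\epsilon$, and the same argument backward in time gives $p\le-3\epsilon$ on $[T,t_j]$. Letting $j\to\infty$ shows that $\lambda_t/\lambda\le-\epsilon$ on $[T,\infty)$.
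\end{proof}

\begin{theorem}\label{mono}
Suppose $\lambda(t)\lesssim t^{-21}$. Then $p(t)$ converges to a limit $-c\le0$, and
\begin{equation}\label{upper}
p(t)\le-c+C\cR(t,\infty).
\end{equation}
Moreover, $\lambda(t')\lesssim\lambda(t)$ for $t'\ge t$, $m\le\lambda^{6/5}$ for large $t$, and $a_k\in L^2(T_0,\infty)$ for $1\le k\le J$.
\end{theorem}
\begin{proof}
By hypothesis, $\cR(t,\infty)\lesssim t^{-11/10}$. Since $p$ is bounded, Theorem \ref{virial} shows that $p$ has a limit $-c$, that \eqref{upper} holds, and that $\ip{\tilde q,A_k}\in L^2_t$. Since $\lambda\to0$, we have $c\ge0$.

By \eqref{beta} and \eqref{upper}, $\lambda_t/\lambda\le Ct^{-11/10}$. This is integrable, so $\lambda(t')\lesssim\lambda(t)$ for $t'\ge t$. Next let $t_2\to\infty$ in Theorem \ref{adiab}. Since $m(t_2)\lesssim\lambda(t_2)\to0$,
\[
m(t)^2\lesssim\lambda(t)^3+\lambda(t)^{5/2}\int_t^\infty\lambda^{1/2}dt'\lesssim\lambda(t)^{5/2}.
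\]
Thus $m\le\lambda^{6/5}$ for large $t$. Finally, \eqref{q} gives $a_k=\ip{\tilde q,A_k}+O(\lambda^{1/5})$, so $a_k\in L^2_t$.
\end{proof}

\section{Proof of Theorem \ref{main}}
The two alternatives are clearly exclusive. Suppose $(2)$ fails. If $\log\|\nabla u(t)\|$ is not $o(t)$, then $p$ does not tend to zero, by \eqref{beta}. In that case $\lambda$ decays exponentially, by Theorem \ref{dich}. So in either case $\lambda(t)\lesssim t^{-21}$, and Theorems \ref{mono} and \ref{core} apply for large $t$.

By \eqref{Ec}, $E_c(t)$ has a limit, and $b_k\in L^2_t$ for $1\le k\le J$. Thus all $a_k$ and $b_k$ with $k\ge1$ tend to zero along some sequence of times, and the limit of $E_c$ is $\kappa^2c^2$. Using \eqref{Ec} again,
\begin{equation}\label{lower}
p(t)^2\le\kappa^{-2}E_c(t)\le c^2+C\Big(\lambda(t)^{1/5}+\int_t^\infty\lambda^{1/5}dt'\Big).
\end{equation}
If $c=0$, then \eqref{lower} gives $|p|\lesssim t^{-8/5}$. Then $\log\lambda$ converges by \eqref{beta}, contradicting $\lambda\to0$. Hence $c>0$.

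Since $\lambda_t/\lambda\to-c$, we now have $\cR(t,\infty)\lesssim\lambda(t)^{1/10}$. So \eqref{upper} and \eqref{lower} give $\lambda_t/\lambda=-c+O(\lambda^{1/10})$. Integrating, and using \eqref{center}, there are $\lambda_0>0$ and $x_0\in\R^2$ such that
\begin{equation}\label{law}
\lambda(t)=\lambda_0e^{-ct}\big(1+O(e^{-ct/10})\big),\qquad|x(t)-x_0|\lesssim\lambda(t)^{6/5}.
\end{equation}
By Theorem \ref{decomp}, with $\gamma=\arg\alpha$,
\[
\|e^{-i\gamma}S^{-1}u-Q\|_{H^1}+\|\lambda S^{-1}n+Q^2\|\lesssim\lambda .
\]
Together with \eqref{law}, this proves \eqref{profile}.

Finally, \eqref{dirac} gives $\|\rho-M\delta_{x_0}\|_{H^{-3}}\lesssim\lambda$. Then \eqref{diraceq} implies that, for $t'\ge t$,
\begin{equation}\label{cauchy}
\|e^{-t'\cA_0}(q,v)(t')-e^{-t\cA_0}(q,v)(t)\|_{H^{-4}}\lesssim e^{-ct}.
\end{equation}
So $e^{-t\cA_0}(q,v)(t)$ converges in $H^{-4}$. Since it is bounded in $\cH$, the limit $Z_+$ lies in $\cH$, and \eqref{rad} holds. \qed

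\section{Prescribing the radiation}
The same estimates, run backward in time, prove Theorem \ref{converse}. The compactness argument is of the type used in \cite{Me90} and \cite{RS}.

\begin{proof}[Proof of Theorem \ref{converse}]
For large $T$, let $S_T$ be the operator $S$ with parameters $\lambda_T=\lambda_0e^{-cT}$ and $x_0$. As $T\to\infty$, $S_T^{-1}e^{T\cA_0}Z_+$ converges weakly to zero. This is clear when $\hat Z_+$ has compact support, and follows in general by density. Let $(r_T,w_T)$ be its orthogonal projection onto $\ker\Pi\subset\cH$. The projection changes it by $o(1)$ in $\cH$.

Let $(u_T,n_T,v_T)$ be the solution with data at time $T$ given by
\[
n_T=S_T(\lambda_T^{-1}N_*+r_T),\qquad v_T=S_T(-c\kappa W_0+w_T),\qquad u_T=\sqrt M\,S_T\psi(N_*+\lambda_Tr_T).
\]
It has mass $M$. Its energy $\lambda_T^{-2}\cV(N_*+\lambda_Tr_T)+\frac12\|v_T\|^2$ is bounded uniformly in $T$. So is its momentum, because $u_T(T)$ is real and $W_0,w_T\perp e_jQ^2$. At time $T$,
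\[
\lambda=\lambda_T,\qquad x(T)=x_0,\qquad m=0,\qquad p=-c,\qquad E_c=\kappa^2c^2 .
\]

Fix a small $\lambda_*>0$. Consider a concentrated interval $[t_*,T]$ on which $\lambda\le\lambda_*$ and $p\le-c/2$. There $\lambda_t/\lambda\le-c/4$, so $\cR(t,T)\lesssim\lambda(t)^{1/10}$. Theorem \ref{adiab} gives $m^2\lesssim\lambda^3$, so $m\le\lambda^{6/5}$. Theorems \ref{virial} and \ref{core} then give
\[
p\le-c+C\lambda^{1/10},\qquad p^2\le c^2+C\lambda^{1/5}.
\]
Thus $p=-c+O(\lambda^{1/10})$. Integrating from $T$ and using \eqref{center} gives \eqref{law} on $[t_*,T]$, with constants independent of $T$. By continuity, these bounds hold on $[T_0,T]$ for some $T_0$ independent of $T$. As in Section 8, \eqref{profile} and \eqref{cauchy} hold uniformly on $[T_0,T]$.

By \eqref{q}, $\tilde q(T)=(1-K)r_T+O(\lambda_T)$. Here $Kr_T\to0$, since $r_T\rightharpoonup0$. Also $S_TW_0\to0$ in $H^{-4}$. Therefore,
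\[
\|(q,v)(T)-e^{T\cA_0}Z_+\|_{H^{-4}}\to0 .
\]
By Theorem \ref{lwp}, a subsequence of these solutions converges weakly, at each $t\ge T_0$, to a solution of \eqref{Z}. The limit satisfies \eqref{profile} and \eqref{rad} by weak lower semicontinuity. Its mass is conserved, and so equals $M$ by \eqref{profile}.
\end{proof}

\begin{thebibliography}{LRSS}
\bibitem[Ag]{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.
\bibitem[BC]{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996), 515--546.
\bibitem[Do]{Do} B. Dodson, \emph{A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton}, Ann. PDE 9 (2023).
\bibitem[FG]{FG} R. L. Frank and Z. Gang, \emph{A non-linear adiabatic theorem for the one-dimensional Landau--Pekar equations}, arXiv:1906.07908.
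\bibitem[GLM]{GLM} T. Ghoul, J. Liu, and N. Masmoudi, \emph{Asymptotic stability of self-similar blow-up for the two-dimensional Zakharov system}, arXiv:2611.16731.
\bibitem[GTV]{GTV} J. Ginibre, Y. Tsutsumi, and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997), 384--436.
\bibitem[GM1]{GM1} L. Glangetas and F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. I}, Comm. Math. Phys. 160 (1994), 173--215.
\bibitem[GM2]{GM2} L. Glangetas and F. Merle, \emph{Concentration properties of blow-up solutions and instability results for Zakharov equation in dimension two. II}, Comm. Math. Phys. 160 (1994), 349--389.
\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.
\bibitem[KM]{KM} N. Kishimoto and M. Maeda, \emph{Construction of blow-up solutions for Zakharov system on $\mathbb T^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 791--824.
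\bibitem[Kw]{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.
\bibitem[LP]{LP} P. D. Lax and R. S. Phillips, \emph{Scattering Theory}, Academic Press, 1967.
\bibitem[LRSS]{LRSS} N. Leopold, S. Rademacher, B. Schlein, and R. Seiringer, \emph{The Landau--Pekar equations: adiabatic theorem and accuracy}, arXiv:1904.12532.
\bibitem[Me90]{Me90} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.
\bibitem[Me93]{Me93} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. 69 (1993), 427--454.
\bibitem[Me96a]{Me96a} F. Merle, \emph{Blow-up results of virial type for Zakharov equations}, Comm. Math. Phys. 175 (1996), 433--455.
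\bibitem[Me96b]{Me96b} F. Merle, \emph{Lower bounds for the blowup rate of solutions of the Zakharov equation in dimension two}, Comm. Pure Appl. Math. 49 (1996), 765--794.
\bibitem[RS]{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.
\bibitem[We83]{We83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.
\bibitem[We85]{We85} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.
\bibitem[We86]{We86} M. I. Weinstein, \emph{On the structure and formation of singularities in solutions to nonlinear dispersive evolution equations}, Comm. Partial Differential Equations 11 (1986), 545--565.
\bibitem[Za]{Za} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972), 908--914.
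\end{thebibliography}
\end{document}
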